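\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\ind}{\mathbf{1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
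\newtheorem{claim}[theorem]{Claim}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Bulk universality, absolute continuity and dimension]
{Bulk universality, absolute continuity and dimension for arbitrary recurrence coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Orthogonal polynomials, Christoffel--Darboux kernel, spacing of zeros, singular spectrum, Hausdorff dimension}
\subjclass[2020]{Primary 42C05; Secondary 47B36, 28A78}

\begin{document}

\begin{abstract}
We relate the local spacing of zeros of orthogonal polynomials to the regularity of the orthogonality measure $\mu$, assuming only that $\mu$ is determinate. We prove that at $\mu$-almost every point the sum, over dyadic scales, of the squared deviations of the Christoffel--Darboux kernel from the sine kernel is comparable to the logarithm of the maximal density of $\mu$ on these scales. The same holds for the deviations of the zeros of quasi-orthogonal polynomials from equal spacing. Consequently, $\mu$ is absolutely continuous if and only if the deviations are square summable, and it has Hausdorff dimension one if and only if they tend to zero along a set of scales of density one. In general, their mean square is comparable to the codimension of $\mu$.
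\end{abstract}

\maketitle

\section{Introduction}
Consider a probability measure $\mu$ on $\RR$ whose support is infinite and whose moments are all finite. Its orthonormal polynomials $(p_n : n \in \NN_0)$ obey
\[
	x p_n(x) = a_n p_{n+1}(x) + b_n p_n(x) + a_{n-1} p_{n-1}(x), \qquad p_{-1} = 0, \quad p_0 = 1,
\]
with \emph{Jacobi parameters} $a_n > 0$ and $b_n \in \RR$. Our only standing assumption is that $\mu$ is \emph{determinate}, or equivalently, that the Jacobi matrix is essentially self-adjoint. This covers all bounded Jacobi parameters, and all those satisfying Carleman's condition $\sum_n 1/a_n = \infty$. The \emph{Christoffel--Darboux kernel} is
\[
	K_n(x, y) = \sum_{k=0}^n p_k(x) p_k(y).
\]
One speaks of \emph{bulk universality} at $x$ when $K_n$, rescaled around $x$, converges to the sine kernel. By the Freud--Levin theorem the zeros of $p_n$ near $x$ are then asymptotically equally spaced, which is called \emph{clock behavior}, see \cite{Simon}.

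Bulk universality usually comes together with absolute continuity. Starting from the measure, it was proved for increasingly general weights, see e.g. \cite{Lubinsky, Totik}. Starting from the Jacobi parameters, it was proved on the absolutely continuous spectrum of ergodic matrices in \cite{ALS}. For unbounded periodically modulated parameters in the Jordan block case, \'Swiderski and Trojan \cite{ST} obtained both absolute continuity and universality from a bounded variation hypothesis. For a general determinate measure, Eichinger, Luki\'c and Simanek \cite{ELS} proved that universality holds almost everywhere with respect to the absolutely continuous part.

The converse fails: Breuer \cite{Breuer} found singular measures with bulk universality at every point of an interval. This left open whether singularity of $\mu$ forces the spacings to be less regular in some finer sense, a question discussed by Breuer and Seelig \cite{BS}. More broadly, the fine structure of zeros for singular measures is an open problem popularized by Simon, see the introduction of \cite{EKLY}. In this article we show that the \emph{rate} of universality determines whether $\mu$ is absolutely continuous, and measures how singular it is otherwise.

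We need a few definitions. For $\xi \in \RR$, we call the zeros of $t \mapsto (t - \xi) K_n(t, \xi)$ the \emph{nodes of degree $n$ through $\xi$}. They are the zeros of the real linear combination of $p_{n+1}$ and $p_n$ which vanishes at $\xi$. In other words, they are the eigenvalues of the truncated Jacobi matrix, with the boundary condition for which $\xi$ is an eigenvalue. Let $s_n(\xi) \in (0, \infty]$ be the distance from $\xi$ to the next node on the right. In particular, if $\xi$ is a zero of $p_n$, then $s_n(\xi)$ is the distance to the next zero of $p_n$. The sequence $(s_n(\xi) : n \in \NN_0)$ is non-increasing, see Lemma~\ref{lem:nodes}.

Fix $\varrho \geq 3$ and write $\sinc(t) = \sin(t)/t$. With $s = s_n(x)$, we set
\begin{align*}
	\gamma_n(x) &= \min\bigg\{1, \ \sup_{|\xi - x| \leq s} \bigg| \frac{s_n(\xi)}{s_n(x)} - 1 \bigg| \bigg\}, \\
	\varepsilon_n(x) &= \min\bigg\{1, \ \sup_{v, w \in [-\varrho, \varrho]} \bigg| \frac{K_n(x + vs, x + ws)}{K_n(x, x)} - \sinc\big(\pi(v - w)\big) \bigg| \bigg\}.
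\end{align*}
Both are equal to $1$ if $s = \infty$. They measure the deviations from clock behavior and from the sine kernel, respectively. For general Jacobi parameters the spacing may decay at any speed, so we group the degrees by their spacing. Let
\[
	\calN_j(x) = \big\{ n \in \NN_0 : 2^{-j-2} < s_n(x) \leq 2^{-j} \big\}, \qquad
	\Gamma_j(x) = \inf_{n \in \calN_j(x)} \gamma_n(x), \qquad
	\calE_j(x) = \sup_{n \in \calN_j(x)} \varepsilon_n(x),
\]
with $\Gamma_j(x) = \calE_j(x) = 1$ if $\calN_j(x)$ is empty. On the side of the measure we consider the maximal density
\[
	\calD_J(x) = \max_{0 \leq j \leq J} 2^j \mu\big((x - 2^{-j}, x + 2^{-j})\big).
\]
Our main result is the following two-sided estimate, see Section~\ref{sec:7a} for the proof.

\begin{maintheorem}
	\label{thm:A}
	There are positive constants $c, C, C'$, depending only on $\varrho$, with the following property. If $\mu$ is determinate, then for $\mu$-almost every $x$ there is $C_x < \infty$ such that for all $J \in \NN_0$,
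	\[
		c \log \calD_J(x) - C_x
		\leq \sum_{j=0}^J \Gamma_j(x)^2
		\leq C \sum_{j=0}^J \calE_j(x)^2
		\leq C' \log \calD_J(x) + C_x.
	\]
\end{maintheorem}

Since $\Gamma_j$ is an infimum and $\calE_j$ is a supremum, it does not matter which degree is used to represent a scale. The first consequence is a characterization of absolute continuity.

\begin{maintheorem}
	\label{thm:B}
	If $\mu$ is determinate, then its absolutely continuous part is the restriction of $\mu$ to the set
	\[
		\Big\{ x \in \RR : \sum_{j=0}^\infty \Gamma_j(x)^2 < \infty \Big\}.
	\]
	The same is true with $\calE_j$ in place of $\Gamma_j$.
\end{maintheorem}

Thus a singular measure always has less regular spacings than an absolutely continuous one, and the dividing line is square summability. To state the second consequence, let $d_-(x)$ and $d_+(x)$ be the lower and the upper limit of $\log \mu((x - r, x + r)) / \log r$ as $r \to 0$. These are the local Hausdorff and packing dimensions of $\mu$.

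\begin{maintheorem}
	\label{thm:C}
	If $\mu$ is determinate, then for $\mu$-almost every $x$,
	\[
		1 - d_-(x) \asymp \limsup_{J \to \infty} \frac{1}{J} \sum_{j=0}^J \Gamma_j(x)^2,
		\qquad
		1 - d_+(x) \asymp \liminf_{J \to \infty} \frac{1}{J} \sum_{j=0}^J \Gamma_j(x)^2,
	\]
	and the same is true with $\calE_j$ in place of $\Gamma_j$. In particular, the following are equivalent:
	\begin{enumerate}[\rm (a)]
		\item $\mu$ vanishes on every Borel set of Hausdorff dimension less than one;
		\item for $\mu$-almost every $x$, $\calE_j(x) \to 0$ along a set of indices $j$ of density one;
		\item for $\mu$-almost every $x$, $\Gamma_j(x) \to 0$ along a set of indices $j$ of density one.
	\end{enumerate}
\end{maintheorem}

For the proofs of Theorems \ref{thm:B} and \ref{thm:C}, see Section~\ref{sec:7b}. The exceptional scales in (b) cannot be avoided, see Example~\ref{ex:cantor}. We point out that $\gamma_n$ involves all boundary conditions. We do not prove the lower bound of Theorem~\ref{thm:A} for a quantity built from the zeros of $p_n$ alone.

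We now compare these results with earlier work. The closest is the article of Eichinger, Luki\'c and Woracek \cite{ELW}. They characterize universality at a given point, with regularly varying scaling, by the condition that the Lebesgue measure is the only tangent measure there. They deduce that such universality on a set makes $\mu$ one-dimensional on it \cite[Theorem 9.2]{ELW}. Theorem~\ref{thm:C} supplies a converse, needs only the spacings, and is quantitative. Theorem~\ref{thm:B} adds a rate and a converse to the almost everywhere result of \cite{ELS}. Rates of universality were first obtained by Bessonov \cite{Bessonov}, for the Szeg\H{o} class on the unit circle. For singular measures, Breuer and Seelig \cite{BS}, building on \cite{LS}, bounded the \emph{size} of the spacings from below in terms of the dimension. Limit cycles of the kernels at countably many points of the Cantor set and of Julia sets were found in \cite{EKLY}. For random decaying coefficients, a link between the dimension and the rigidity of zeros can be seen by comparing \cite{KS} with \cite{AN}. In their form, Theorems \ref{thm:B} and \ref{thm:C} resemble the solution of Carleson's $\varepsilon^2$-conjecture \cite{JTV} and the Bishop--Jones theorem on wiggly sets \cite{BJ}.

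The proofs compare both sides of Theorem~\ref{thm:A} with the hyperbolic derivative of the Weyl function $m$, in three steps. First, if $m$ is within $\eta$ of a constant at some scale, then the kernel is within $O(\eta)$ of the sine kernel. The linear dependence on $\eta$ is essential, and it does not follow from the continuity of the inverse spectral map used in \cite{ELS, ELW}. We obtain it from Cauchy's formula and an a priori bound on transfer matrices. The proof of that bound is modelled on the non-degeneracy lemma for the obstacle problem \cite{Caffarelli}. Second, if the spacings are nearly equal, then the hyperbolic derivative is much smaller than $\eta$ at a larger scale. This is an improvement of flatness argument in the style of De Giorgi. Third, we compare square functions of the hyperbolic derivative with $\log \Im m$. Such comparisons go back to \cite{AAN, GN, LN}, and the idea that a measure of full dimension is nearly uniform at most scales is familiar from \cite{HS}. We prove the versions that we need, for measures which need not be doubling, by means of conditioned Brownian motion and exponential weights, compare \cite{BM}.

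Section~\ref{sec:2} collects the facts on quadratures and transfer matrices. The first step is carried out in Sections \ref{sec:3} and \ref{sec:4}, the second in Section~\ref{sec:5}, and the third in Section~\ref{sec:6}. The main theorems are deduced in Section~\ref{sec:7}, and examples are given in Section~\ref{sec:8}.

\subsection*{Notation}
We write $A \lesssim B$ if $A \leq CB$ with $C$ depending at most on $\varrho$, and $A \asymp B$ if $A \lesssim B \lesssim A$. Any further dependence is shown by a subscript. The upper half-plane is $\CC_+$, and $F^\#(z) = \overline{F(\bar z)}$. The Poisson kernel is $\calP_y(t) = \frac{1}{\pi} \frac{y}{t^2 + y^2}$.

\section{Preliminaries}
\label{sec:2}

\subsection{Quadratures}
The following facts are classical, see \cite[Chapters 1 and 2]{Akhiezer} and \cite{Simon}. Let
\[
	m(z) = \int_\RR \frac{\ud \mu(t)}{t - z}, \qquad z \in \CC_+.
\]
Let $(q_n)$ be the solution of the recurrence with $q_{-1} = -1$ and $q_0 = 0$, where $a_{-1} = 1$. Every non-zero real linear combination of $p_n$ and $q_n$ has only real zeros. Since $\mu$ is determinate, for $x \in \RR$ and $z \in \CC_+$,
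\begin{equation}
	\label{eq:det}
	\sum_{k=0}^\infty \big(p_k(x)^2 + q_k(x)^2\big) = \infty, \qquad
	\sum_{k=0}^\infty |q_k(z) + m(z) p_k(z)|^2 = \frac{\Im m(z)}{\Im z}.
\end{equation}
The nodes of degree $n$ through $\xi$ are real and simple. Their number $N$ equals $n+1$, unless $p_n(\xi) = 0$, in which case $N = n$. Let $\nu_{n, \xi}$ be the measure with mass $1/K_n(t, t)$ at each node $t$. It has the same moments as $\mu$ up to order $2N - 2$. Its Cauchy transform and $m(z)$ belong to the same Weyl disc, so
\begin{equation}
	\label{eq:weyl}
	\bigg| m(z) - \int_\RR \frac{\ud \nu_{n, \xi}(t)}{t - z} \bigg| \leq \frac{1}{K_n(z, \bar z) \Im z}, \qquad z \in \CC_+.
\end{equation}

\begin{lemma}
	\label{lem:nodes}
	Let $\xi_1 = \xi + s_n(\xi) < \infty$. Then $(\xi, \xi_1)$ meets $\supp \mu$, and
	\[
		s_{n+1}(\xi) \leq s_n(\xi), \qquad s_{n-1}(\xi) \leq s_n(\xi) + s_n(\xi_1).
	\]
\end{lemma}
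\begin{proof}
	The polynomial $\Pi(t) = (t - \xi) K_n(t, \xi)^2 / (t - \xi_1)$ has degree $2N - 2 \leq 2n$, and its zeros are the nodes. Hence its integral vanishes with respect to $\mu$, and so also with respect to $\nu_{n+1, \xi}$. Since $\Pi \geq 0$ outside $(\xi, \xi_1)$, this interval meets $\supp \mu$. If $\nu_{n+1, \xi}$ had no atom in $(\xi, \xi_1]$, all its atoms would be zeros of $\Pi$ other than $\xi_1$. There are at most $n$ such points, a contradiction.

	The last inequality is clear if $p_n(\xi) = 0$, since then $K_{n-1}(\cdot, \xi) = K_n(\cdot, \xi)$. Otherwise, let $\xi_2 = \xi_1 + s_n(\xi_1)$, which we may assume to be finite. The nodes form a level set of $p_{n+1}/p_n$, so $p_n$ has exactly one zero in $(\xi_1, \xi_2)$. As $K_{n-1}(\xi_k, \xi) = -p_n(\xi_k) p_n(\xi)$ for $k = 1, 2$, the polynomial $K_{n-1}(\cdot, \xi)$ changes sign there.
\end{proof}

\subsection{The Weyl function}
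Let $u = \Im m$. The \emph{hyperbolic derivative} of $m$ is
\[
	\delta(z) = \frac{|m'(z)| \Im z}{\Im m(z)} = |\nabla \log u(z)| \Im z.
\]
By the Schwarz--Pick lemma, $\delta \leq 1$. Thus $\log u$ is $1$-Lipschitz for the metric $|\mathrm{d} z|/\Im z$, which is Harnack's inequality.

Given $x \in \RR$ and $r > 0$, write $m(x + ir) = \alpha + i \beta$ and set
\[
	M(z) = \frac{m(x + rz) - \alpha}{\beta}, \qquad f(z) = \frac{M(z) - i}{M(z) + i}.
\]
Then $M(i) = i$ and $|f(z)| \leq |z - i|/|z + i|$, so
\begin{equation}
	\label{eq:delta}
	\delta(x + rz) = \frac{2 |f'(z)| \Im z}{1 - |f(z)|^2} \leq \frac{1}{2} |z + i|^2 |f'(z)|.
\end{equation}
We measure the flatness of $m$ by
\[
	\eta(x, r) = \sup_{\Im z \geq 1} \frac{|f(z)|}{|z|^{4/5}} \in (0, 1].
\]
For $L \geq 1$, we say that the scale $r$ is \emph{$L$-regular at $x$} if
\begin{equation}
	\label{eq:regular}
	u(x + iy) \leq L (y/r)^{1/2} u(x + ir) \qquad \text{for all } y \geq r.
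\end{equation}

\subsection{Transfer matrices}
Keep $x$ and $r$ fixed, and define
\[
	P_k(z) = \sqrt{r \beta} \, p_k(x + rz), \qquad
	Q_k(z) = \sqrt{r/\beta} \, (q_k + \alpha p_k)(x + rz), \qquad
	V_k = Q_k + i P_k.
\]
We also set
\[
	\calK_n(z, w) = \sum_{k=0}^n P_k(z) P_k(w), \qquad
	\tau_n(z) = \sum_{k=0}^n \big( |P_k(z)|^2 + |Q_k(z)|^2 \big), \qquad
	t_n = \frac{1}{2} \tau_n(0),
\]
with $t_{-1} = 0$. Note that $2 |P_k|^2 + 2|Q_k|^2 = |V_k|^2 + |V_k^\#|^2$. By \eqref{eq:det}, $t_n \to \infty$, and the sequence $\Psi_k = V_k - f V_k^\# = 2i (Q_k + M P_k)/(M + i)$ satisfies
\begin{equation}
	\label{eq:psi}
	\sum_{k=0}^\infty |\Psi_k(z)|^2 = \frac{1 - |f(z)|^2}{\Im z}, \qquad z \in \CC_+.
\end{equation}
Let $[F, G]_n = r^{-1} a_n (F_{n+1} G_n - F_n G_{n+1})$. If $F$ and $G$ solve the recurrence at $x + rz$ and $x + rw$, respectively, then
\begin{equation}
	\label{eq:green}
	[F, G]_n - [F, G]_{n-1} = (z - w) F_n G_n, \qquad n \geq 0.
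\end{equation}
In particular, $[V(z), V^\#(z)]_n = -2i$ for all $n \geq -1$. Hence there are unique polynomials $A_n$ and $B_n$ such that
\begin{equation}
	\label{eq:AB}
	V_k^\#(z) = A_n(z) V_k^\#(0) + B_n(z) V_k(0), \qquad k \in \{n, n+1\}.
\end{equation}
They are the entries of the transfer matrix in the basis $V^\#(0), V(0)$. We have $A_{-1} = 1$ and $B_{-1} = 0$. We omit the index $n$ when no confusion can arise.

\begin{lemma}
	\label{lem:AB}
	For every $n \geq -1$ the following hold.
	\begin{enumerate}[\rm (a)]
		\item $A(0) = 1$, $B(0) = 0$, $A'(0) = -it_n$ and $A A^\# - B B^\# = 1$. Moreover, $|A|^2 \geq 1 + |B|^2$ on $\overline{\CC_+}$.
		\item For $\xi \in \RR$ and $z \in \CC$, we have $\tau_n(z) \leq 2 t_n e^{4 t_n |z|}$ and
		\[
			|A(z) - A(\xi)|, \ |B(z) - B(\xi)| \leq \big(e^{\tau_n(\xi) |z - \xi|} - 1\big) |A(\xi)|.
		\]
		\item On $\CC_+$, the function $U = A^\# - f B$ has no zeros, and $f_n = (fA - B^\#)/U$ satisfies
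		\[
			|f_n| < 1, \qquad U (A + f_n B) = 1, \qquad
			t_{n+1} - t_n \leq \frac{1}{2 (1 - |f_n(z)|)^2 \Im z}.
		\]
		\item With $E = A - B^\#$,
		\[
			\calK_n(z, w) = \frac{E^\#(z) E(w) - E(z) E^\#(w)}{2i (z - w)}.
		\]
	\end{enumerate}
\end{lemma}
\begin{proof}
	Define $A_n^\xi$ and $B_n^\xi$ as in \eqref{eq:AB}, with $\xi$ in place of $0$. Applying \eqref{eq:green} to $[V(\xi), V^\#(z)]$ and $[V^\#(z), V^\#(\xi)]$, we get
	\[
		A_n^\xi(z) = 1 - \frac{i}{2} (z - \xi) \sum_{k=0}^n V_k(\xi) V_k^\#(z), \qquad
		B_n^\xi(z) = \frac{i}{2} (z - \xi) \sum_{k=0}^n V_k^\#(\xi) V_k^\#(z).
	\]
	This gives the values at $0$ in (a), and the determinant identity is $[V(z), V^\#(z)]_n = -2i$. Applying \eqref{eq:green} to $V^\#(z)$ and its complex conjugate gives $|A|^2 - |B|^2 = 1 + \Im z \sum_{k=0}^n |V_k^\#(z)|^2$.

	To prove (b), let $e_k = 1 + |A_k^\xi(z) - 1| + |B_k^\xi(z)|$. Then $|V_k^\#(z)| \leq e_{k-1} |V_k(\xi)|$, hence
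	\[
		e_k \leq e_{k-1} \big(1 + |z - \xi| |V_k(\xi)|^2\big),
	\]
	and so $e_n \leq e^{\tau_n(\xi) |z - \xi|}$. For $\xi = 0$ this yields the bound on $\tau_n$. The other bounds follow from $|B(\xi)| \leq |A(\xi)|$ and
	\[
		A(z) = A^\xi(z) A(\xi) + B^\xi(z) \overline{B(\xi)}, \qquad
		B(z) = A^\xi(z) B(\xi) + B^\xi(z) \overline{A(\xi)}.
	\]

	Next, $\Psi_k = U V_k(0) - (fA - B^\#) V_k^\#(0)$ for $k \in \{n, n+1\}$. By \eqref{eq:green} applied to $\Psi$ and $\overline{\Psi}$, together with \eqref{eq:psi},
	\[
		|U|^2 - |fA - B^\#|^2 = \Im z \sum_{k > n} |\Psi_k|^2 > 0.
	\]
	Thus $U \neq 0$ and $|f_n| < 1$. Keeping only the term $k = n+1$, we obtain $(1 - |f_n|)^2 |V_{n+1}(0)|^2 \Im z \leq 1$. The identity in (c) follows from (a).

	Finally, $2i P_k(z) = E^\#(z) V_k(0) - E(z) V_k^\#(0)$ for $k \in \{n, n+1\}$, and $(z - w) \calK_n(z, w) = [P(z), P(w)]_n$. This proves (d).
\end{proof}

Since $|A| > |B|$ on $\RR$, we can write $E = |E| e^{-i \varphi}$ there, with $\varphi$ real analytic and $\varphi(0) = 0$. By Lemma~\ref{lem:AB}(d), for real $\xi$ and $\xi'$,
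\begin{equation}
	\label{eq:phase}
	\calK_n(\xi, \xi') = |E(\xi) E(\xi')| \frac{\sin(\varphi(\xi) - \varphi(\xi'))}{\xi - \xi'}, \qquad
	\calK_n(\xi, \xi) = |E(\xi)|^2 \varphi'(\xi).
\end{equation}
Hence $\varphi$ is increasing for $n \geq 0$. The rescaled spacing $\sigma_n(\xi) = s_n(x + r\xi)/r$, when finite, is determined by
\begin{equation}
	\label{eq:spacing}
	\varphi\big(\xi + \sigma_n(\xi)\big) = \varphi(\xi) + \pi.
\end{equation}

\section{Asymptotics of the transfer matrices}
\label{sec:3}
In this section we show that flatness of $m$ makes the transfer matrices almost diagonal. We fix
\[
	h = 2^{10}, \qquad t_* = 2^{-21}.
\]
The first lemma propagates a bound on $\tau_n(0)$ over an arbitrarily long interval, with no loss depending on its length.

\begin{lemma}
	\label{lem:apriori}
	Let $R \geq 2h$. Suppose that $t_n \leq t_*$ and $|f(\xi + ih)| \leq \frac{1}{2}$ for $\xi \in [-R, R]$. Then $\tau_n(\xi) \leq 16/h$ for $\xi \in [-R/2, R/2]$.
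\end{lemma}
\begin{proof}
	We may assume that $n \geq 0$. We first show that
	\begin{equation}
		\label{eq:growth}
		\log \tau(\xi + ih) - \log \tau(\xi) > \tfrac{1}{64} \qquad \text{whenever } |\xi| \leq R \text{ and } \tau(\xi) > 16/h.
	\end{equation}
	Let $z = \xi + ih$. For each $k$, apply a real rotation to $(P_k, Q_k)$ to get a pair $(F, \tilde{F})$ with $F(\xi) = 0$. The polynomial $\tilde{F}$ has only real zeros, so $|\tilde{F}(z)| \geq |\tilde{F}(\xi)|$. Moreover, $2F = e^{i\theta} V_k + e^{-i\theta} V_k^\#$ for some real $\theta$. Let $\|\cdot\|$ be the Euclidean norm over $0 \leq k \leq n$. Summing over $k$ gives
	\[
		\tau(z) - \tau(\xi) \geq \tfrac{1}{4} \big( \|V^\#(z)\| - \|V(z)\| \big)^2.
	\]
	By \eqref{eq:psi}, $\|V(z)\| \leq h^{-1/2} + \frac{1}{2} \|V^\#(z)\|$. As $\tau(z) > 16/h$, this forces $\|V^\#(z)\| \geq 4 h^{-1/2}$, and hence $\|V(z)\| \leq \frac{3}{4} \|V^\#(z)\|$. Therefore $\tau(z) - \tau(\xi) \geq \frac{1}{64} \|V^\#(z)\|^2 \geq \frac{1}{64} \tau(z)$, which proves \eqref{eq:growth}.

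	Now suppose that $\tau(\xi_0) > 16/h$ for some $|\xi_0| \leq R/2$. On the rectangle $|\Re z - \xi_0| \leq R/2$, $0 \leq \Im z \leq R/2$, consider the continuous subharmonic function
	\[
		g(z) = \log \frac{h \tau(z)}{16} - w(z), \qquad
		w(z) = \frac{1}{64 h} \bigg( \Im z + \frac{\Re \big((z - \xi_0)^2\big)}{R} \bigg).
	\]
	On the top and on the vertical sides $w \geq R/(256 h)$, whereas by Lemma~\ref{lem:AB}(b) the first term is at most $8 t_n R \leq R/(256 h)$. Since $g(\xi_0) > 0$, the maximum of $g$ is positive, and it is attained at a point $\xi$ of the bottom side. As $w(\xi) \geq 0$, we have $\tau(\xi) > 16/h$. But $w(\xi + ih) - w(\xi) \leq \frac{1}{64}$, so \eqref{eq:growth} gives $g(\xi + ih) > g(\xi)$, a contradiction.
\end{proof}

\begin{theorem}
	\label{thm:transfer}
	There is an absolute constant $\eta_0 > 0$ such that the following holds if $\eta = \eta(x, r) \leq \eta_0$, $n \geq -1$ and $t_n \leq t_*$. For $|z| \leq \eta^{-9/8}$,
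	\begin{equation}
		\label{eq:small}
		\bigg| \frac{B^\#(z)}{A^\#(z)} \bigg| \lesssim \eta (1 + |z|)^{5/6} \quad \text{if } \Im z \leq 2, \qquad\quad
		|f_n(z)| \lesssim \eta |z|^{5/6} \quad \text{if } \Im z \geq 2.
	\end{equation}
	Moreover,
	\begin{equation}
		\label{eq:step}
		t_{n+1} - t_n \lesssim \eta.
	\end{equation}
	Finally, for every $T > 0$, if $\eta$ is small enough depending on $T$, then
	\begin{equation}
		\label{eq:A}
		A(z) = e^{-i t_n z} + O_T(\eta^{9/8}), \qquad |z| \leq T, \quad \Im z \geq -2.
	\end{equation}
\end{theorem}
\begin{proof}
	Let $R = \frac{1}{2} (2\eta)^{-5/4}$, so that $|f(z)| \leq \frac{1}{2}$ for $|z| \leq 2R$, $\Im z \geq 1$. By Lemma~\ref{lem:apriori}, $\tau(\xi) \leq \frac{1}{64}$ for $|\xi| \leq R/2$. For such $\xi$, and $z = \xi + iy$ with $|y| \leq 3$, Lemma~\ref{lem:AB}(b) gives
	\[
		|A^\#(z)| \geq 0.9 |A(\xi)| \geq 0.9, \qquad |B(z)|, \ |B^\#(z)| \leq 1.1 |A(\xi)|.
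	\]
	If in addition $y \geq 1$, then $|U(z)| \geq 0.35$.

	Fix $y_0 \in \{1, 3\}$. In the disc $|z| \leq R/2$ define
	\[
		\Phi(z) = \begin{cases} f_n(z) & \text{if } \Im z > y_0, \\ -B^\#(z)/A^\#(z) & \text{if } \Im z < y_0. \end{cases}
	\]
	By the above bounds and Lemma~\ref{lem:AB}, $\Phi$ is analytic off the line $\Im z = y_0$, $|\Phi| \leq 2$ and $\Phi(0) = 0$. Its jump across the line is
	\[
		f_n + \frac{B^\#}{A^\#} = \frac{f}{A^\# U},
	\]
	which has modulus at most $4 \eta |z|^{4/5}$. We apply Cauchy's formula to the two parts of the disc and subtract the value at $0$. For $|z| \leq R/4$ with $|\Im z - y_0| \geq 1$, we get
	\[
		|\Phi(z)| \lesssim \frac{|z|}{R} + \eta \int_{\Im \zeta = y_0} \frac{|z| \, |\zeta|^{4/5}}{|\zeta| \, |\zeta - z|} \, |\mathrm{d} \zeta|
		\lesssim \eta (1 + |z|)^{4/5} \log(2 + |z|).
	\]
	The choices $y_0 = 3$ and $y_0 = 1$ give the two estimates in \eqref{eq:small}. In particular, $|f_n(i/\eta)| \leq \frac{1}{2}$, so \eqref{eq:step} follows from Lemma~\ref{lem:AB}(c).

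	It remains to prove \eqref{eq:A}. By Lemma~\ref{lem:AB}(a), the function $g(z) = (\log A(z) + i t_n z)/z^2$ is analytic on $\overline{\CC_+}$, and $z g(z) \to i t_n$ at infinity. Its real part on $\RR$ is
	\[
		\omega(\xi) = \frac{\log |A(\xi)|}{\xi^2} = -\frac{1}{2 \xi^2} \log \bigg( 1 - \bigg| \frac{B(\xi)}{A(\xi)} \bigg|^2 \bigg) \geq 0.
	\]
	Hence
	\[
		g(z) = \frac{1}{\pi i} \int_\RR \frac{\omega(\xi)}{\xi - z} \ud \xi, \qquad \int_\RR \omega(\xi) \ud \xi = \pi t_n.
	\]
	Let $T \geq 1$, $z \in \CC_+$ and $|z| \leq T$. The range $|\xi| > \eta^{-9/8}$ contributes $O(\eta^{9/8})$ to $g(z)$. For $2T \leq |\xi| \leq \eta^{-9/8}$, \eqref{eq:small} gives $|B/A| \lesssim \eta^{1/16}$ and $\omega(\xi) \lesssim \eta^2 |\xi|^{-1/3}$, so this range contributes $O(\eta^2)$. The function $B^\#/A^\#$ vanishes at $0$, and it is analytic and $O_T(\eta)$ within distance $2$ of $[-2T, 2T]$. Thus $\omega$ and $\omega'$ are $O_T(\eta^2)$ on this interval, which therefore contributes $O_T(\eta^2)$. This proves \eqref{eq:A} for $\Im z \geq 0$. For $-2 \leq \Im z < 0$ we use
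	\[
		A A^\# = \bigg( 1 - \frac{B}{A} \cdot \frac{B^\#}{A^\#} \bigg)^{-1} = 1 + O_T(\eta^2). \qedhere
	\]
\end{proof}

\section{The Christoffel--Darboux kernel}
\label{sec:4}
In this section we deduce a rate of universality which is valid at every point. Let $S_0 = 2^{27}$, so that $S_0 t_* > 16 \pi$.

\begin{theorem}
	\label{thm:kernel}
	Let $S \geq S_0$, and suppose that $\eta = \eta(x, r)$ is small enough depending on $S$ and $\varrho$. Then there is $n$ with $Sr/4 < s_n(x) \leq Sr$. Every such $n$ satisfies
	\[
		t_n \leq t_*, \qquad t_n \sigma_n(0) = \pi + O_S(\eta), \qquad \varepsilon_n(x) = O_S(\eta).
	\]
\end{theorem}
\begin{proof}
	Let $t_n \leq t_*$. By Theorem~\ref{thm:transfer}, $E(z) = e^{-i t_n z} + O_S(\eta)$ for $|z| \leq (\varrho + 1) S$, $|\Im z| \leq 2$. By Lemma~\ref{lem:AB}(d) and Cauchy's estimates, for $\xi, \xi' \in [-\varrho S, \varrho S]$,
	\begin{equation}
		\label{eq:sine}
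		\varphi(\xi) = t_n \xi + O_S(\eta), \qquad
		\calK_n(\xi, \xi') = t_n \sinc\big(t_n (\xi - \xi')\big) + O_S(\eta).
	\end{equation}
	By \eqref{eq:step}, there is $n$ with $t_n = 3\pi/(2S) + O(\eta)$. For this $n$ we have $\varphi(S/4) < \pi < \varphi(S)$, that is, $S/4 < \sigma_n(0) < S$.

	Let $n_*$ be the last index with $t_{n_*} \leq t_*$. By \eqref{eq:step}, $t_{n_*} \geq t_*/2$, so \eqref{eq:sine} gives $\sigma_{n_*}(0) < S/4$. By Lemma~\ref{lem:nodes}, every $n$ with $S/4 < \sigma_n(0) \leq S$ is smaller than $n_*$, hence \eqref{eq:sine} applies to it. Now \eqref{eq:spacing} gives $t_n \sigma_n(0) = \pi + O_S(\eta)$. In particular, $t_n \geq \pi/(2S)$, and the bound on $\varepsilon_n(x)$ follows from \eqref{eq:sine}.
\end{proof}

\begin{corollary}
	\label{cor:upper}
	For all $x \in \RR$ and $j \in \NN_0$, we have $\Gamma_j(x) \lesssim \calE_j(x) \lesssim \eta(x, 2^{-j}/S_0)$.
\end{corollary}
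\begin{proof}
	The second inequality follows from Theorem~\ref{thm:kernel} if $\eta$ is small, and it is trivial otherwise. For the first one, suppose that $\varepsilon = \varepsilon_n(x)$ is small, and let $s = s_n(x)$ and $|v| \leq 1$. For a suitable absolute constant $C$, the function $w \mapsto K_n(x + vs, x + ws)$ is positive on $[v, v + 1 - C\varepsilon]$ and negative at $v + 1 + C\varepsilon$. Hence $\gamma_n(x) \leq C \varepsilon$.
\end{proof}

\section{Improvement of flatness}
\label{sec:5}
In this section we go in the opposite direction, from the spacings to the Weyl function. No smallness of $\eta$ is assumed.

\begin{theorem}
	\label{thm:flat}
	Let $L \geq 1$, $S \geq S_0$ and $S > 16 L^2$. Let $\Lambda \geq 3$ satisfy $16 \Lambda^7 < e^{2\pi\Lambda/S}$. There is $C = C(L, S, \Lambda)$, independent of $\mu$, with the following property. If $r$ is $L$-regular at $x$ and $Sr/4 < s_n(x) \leq Sr$, then
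	\[
		\delta(x + rz) \leq \Lambda^{-1} \eta(x, r) + C \gamma_n(x)
		\qquad \text{for } |\Re z| \leq \Lambda^2, \quad \Lambda \leq \Im z \leq 2\Lambda.
	\]
\end{theorem}
\begin{proof}
	Suppose not. Then there is a sequence of data $(\mu, x, r, n, z)$ for which the inequality fails with $C \to \infty$. We suppress the index of this sequence and pass to subsequences freely. By \eqref{eq:delta} and Cauchy's estimates, $\delta(x + rz) = O_\Lambda(\eta)$. Hence $\gamma_n(x) = o(\eta)$, that is,
	\begin{equation}
		\label{eq:clock}
		\sigma_n(\xi) = \sigma_n(0) + o(\eta) \qquad \text{uniformly for } |\xi| \leq \sigma_n(0).
	\end{equation}
	We may assume that $\sigma_n(0) \to \sigma \in [S/4, S]$, and that $f/\eta \to F$ locally uniformly in $\Im z > 1$. Then $|F(z)| \leq |z|^{4/5}$.

	\begin{claim}
		\label{clm:decay}
		There is $c_0 \in \CC$ such that $F(z) - c_0 = O\big(|z|^2 e^{-2\pi \Im z/\sigma}\big)$ for $\Im z \geq 2$.
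	\end{claim}

	Let us first see that the claim finishes the proof. It shows that $F'(z) e^{-2\pi i z/\sigma}/z$ has polynomial growth in $\Im z \geq 2$. On the line $\Im z = 2$ this function is bounded by $4$, because $|F(z)| \leq |z|^{4/5}$. By the Phragm\'en--Lindel\"of principle,
	\[
		|F'(z)| \leq 4 |z| e^{-2\pi \Im z/S}, \qquad \Im z \geq 2.
	\]
	Now \eqref{eq:delta} gives $\limsup \delta(x + rz)/\eta \leq 16 \Lambda^6 e^{-2\pi\Lambda/S} < \Lambda^{-1}$ along our sequence, a contradiction. We prove the claim by considering three cases.

	\emph{Case 1: $\eta \to 0$.} By Theorem~\ref{thm:kernel}, $t_n \leq t_*$ and $t_n \to \pi/\sigma$, so Theorem~\ref{thm:transfer} applies. We write
	\[
		\frac{B^\#}{A} = \frac{B^\#}{A^\#} \cdot \frac{A^\#}{A} \quad \text{for } |\Im z| \leq 2, \qquad\quad
		\frac{B^\#}{A} = f - \frac{f_n}{A^2 (1 + f_n B/A)} \quad \text{for } \Im z \geq 2,
	\]
	where the second identity comes from Lemma~\ref{lem:AB}(c). By \eqref{eq:small} and \eqref{eq:A}, we may assume that $B^\#/(\eta A)$ converges locally uniformly in $\Im z > -2$ to a function $G$, and
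	\begin{equation}
		\label{eq:G}
		|G(z)| \lesssim (1 + |z|)^{5/6} \quad (\Im z \geq 0), \qquad
		|F(z) - G(z)| \lesssim |z|^{5/6} e^{-2\pi \Im z/\sigma} \quad (\Im z \geq 2).
	\end{equation}
	Since $E = A (1 - B^\#/A)$ and the error in \eqref{eq:A} is $o(\eta)$, we have
	\[
		\varphi(\xi) = t_n \xi + \eta \Im G(\xi) + o(\eta)
	\]
	locally uniformly on $\RR$. Let $H(z) = G(z + \sigma) - G(z)$. By \eqref{eq:spacing} and \eqref{eq:clock},
	\[
		\pi = t_n \sigma_n(0) + \eta \Im H(\xi) + o(\eta), \qquad |\xi| < \sigma.
	\]
	Hence $\Im H$ is constant on $(-\sigma, \sigma)$, and by analyticity on $\RR$. By reflection, \eqref{eq:G} and Liouville's theorem, $H$ is constant. The constant is zero, because $G$ grows sublinearly. Thus $G(z) = \tilde{G}(e^{2\pi i z/\sigma})$ with $\tilde{G}$ analytic in the punctured unit disc. By \eqref{eq:G} the singularity at $0$ is removable, and the claim holds with $c_0 = \tilde{G}(0)$.

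	In the remaining cases $\eta$ tends to a positive limit. We may assume that $M$ converges locally uniformly to a Herglotz function $M_\infty$ with $M_\infty(i) = i$. By \eqref{eq:regular},
	\begin{equation}
		\label{eq:Minfty}
		\Im M_\infty(iy) \leq L \sqrt{y}, \qquad y \geq 1.
	\end{equation}
	Let $M^\xi$ be obtained from the Cauchy transform of $\nu_{n, x + r\xi}$ by the same affine changes which turn $m$ into $M$. Its representing measure has mass $1/\calK_n(t, t)$ at each rescaled node $t$. By \eqref{eq:weyl},
	\begin{equation}
		\label{eq:weyl2}
		|M(z) - M^\xi(z)| \leq \frac{1}{\calK_n(z, \bar z) \Im z}.
	\end{equation}
	We shall use that convergence of Herglotz functions implies vague convergence of their measures.

	\emph{Case 2: $t_n \to \infty$.} We show that this cannot happen. Since $P_k$ and $Q_k$ have only real zeros, $\tau_n(iy) \geq \tau_n(0) \to \infty$ for every $y > 0$. The sums $\sum_k |Q_k(iy) + M(iy) P_k(iy)|^2$ stay bounded, so $\calK_n(iy, -iy) \to \infty$. By \eqref{eq:weyl2}, $M^\xi \to M_\infty$ for every $\xi$. The measure of $M^\xi$ vanishes on $(\xi, \xi + \sigma_n(\xi))$. Letting $\xi$ range over $(-\sigma, 0]$ and using \eqref{eq:clock}, we see that the measure $\mu_\infty$ of $M_\infty$ vanishes on $(-\sigma, \sigma)$. Hence, with $b \geq 0$ being the coefficient of the linear term of $M_\infty$,
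	\[
		\frac{\Im M_\infty(i\sigma)}{\sigma} = b + \int_\RR \frac{\ud \mu_\infty(t)}{t^2 + \sigma^2}
		\geq \frac{1}{2} \bigg( b + \int_\RR \frac{\ud \mu_\infty(t)}{t^2 + 1} \bigg) = \frac{1}{2}.
	\]
	By \eqref{eq:Minfty}, $\sigma \leq 4L^2 < S/4$, a contradiction.

	\emph{Case 3: $t_n$ is bounded.} By Lemma~\ref{lem:AB}(b), we may assume that $A$ and $B$ converge locally uniformly to entire functions of exponential type. Denote the resulting limits of $E$, $\varphi$ and $\calK_n$ by $E$, $\varphi$ and $\calK$. The identity $|A|^2 - |B|^2 = 1$ on $\RR$ persists, so $E$ has no real zeros, $\varphi$ is real analytic, and \eqref{eq:phase} holds. By \eqref{eq:spacing} and \eqref{eq:clock},
	\[
		\varphi(\xi + \sigma) = \varphi(\xi) + \pi
	\]
	for $|\xi| < \sigma$, and hence for all real $\xi$. In particular, $\varphi$ is strictly increasing. Let $D(z) = z \calK(z, 0)$, so that $D = |E| \sin \varphi$ on $\RR$. By the Cauchy--Schwarz inequality,
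	\begin{equation}
		\label{eq:CS}
		|D(z)|^2 \leq |z|^2 \calK(0, 0) \calK(z, \bar z),
	\end{equation}
	thus $\varphi'(0) = \calK(0, 0) > 0$. By Hurwitz's theorem $D$ has only real zeros. They are the points of $\sigma \ZZ$, and they are simple. As $D$ is real and of exponential type, $D(z) = c_1 e^{\kappa z} \sin(\pi z/\sigma)$ with real $\kappa$ and $c_1 \neq 0$. By \eqref{eq:phase},
	\[
		\calK(k\sigma, k\sigma) = \frac{D'(k\sigma)^2}{\varphi'(k\sigma)} = \calK(0, 0) e^{2\kappa k \sigma}, \qquad k \in \ZZ.
	\]
	By \eqref{eq:weyl2} and \eqref{eq:CS}, we may assume that $M^0$ converges to a Herglotz function $M_*$. Its measure has mass $1/\calK(k\sigma, k\sigma)$ at $k\sigma$, and no other mass. It must integrate $(1 + t^2)^{-1}$, so $\kappa = 0$. Therefore
	\[
		M_*(z) = c_2 + c_3 z - c_4 \cot(\pi z/\sigma), \qquad
		M_\infty(z) - M_*(z) = O\big(|z|^2 e^{-2\pi \Im z/\sigma}\big) \quad (\Im z \geq 2),
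	\]
	where we used \eqref{eq:weyl2} and \eqref{eq:CS} again. By \eqref{eq:Minfty}, $c_3 = 0$. Hence $M_\infty$ differs from the constant $c_2 + i c_4$ by $O(|z|^2 e^{-2\pi \Im z/\sigma})$. The map $w \mapsto (w - i)/(w + i)$ is Lipschitz on $\overline{\CC_+}$ and $\eta$ has a positive limit, so the claim follows.
\end{proof}

\section{Square functions}
\label{sec:6}
This section concerns only the positive harmonic function $u$. For $j \in \ZZ$ and $J \in \NN_0$ we set
\[
	y_j = 2^{-j}, \qquad u_j(\xi) = u(\xi + i y_j), \qquad u_J^* = \max_{0 \leq j \leq J} u_j.
\]

\subsection{Conditioned Brownian motion}
For $0 < r \leq 1$, let
\[
	\calS(x, r) = \int_r^1 \int_\RR \calP_y(x - \xi) \delta(\xi + iy)^2 \ud \xi \, \frac{\mathrm{d} y}{y}.
\]

\begin{proposition}
	\label{prop:BM}
	There are absolute constants $c, C > 0$ such that for $\mu$-almost every $x$ and all $r \in (0, 1]$,
	\[
		c \calS(x, r) - C_x \leq \log u(x + ir) \leq C \calS(x, r) + C_x.
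	\]
\end{proposition}
\begin{proof}
	Let $z_0 = 2i$ and $k_x(\xi + iy) = \calP_y(x - \xi)$. Let $Z$ be the Brownian motion in $\CC_+$ started at $z_0$ and conditioned by $u$, that is, with drift $\nabla \log u$. By Doob's theorem \cite{Doob}, at its lifetime $Z$ converges to a real point $X$ with law $\pi k_x(z_0) \ud\mu(x)/u(z_0)$, which is equivalent to $\mu$. Moreover, given $X = x$, the process $Z$ is the Brownian motion conditioned by $k_x$. We write $\EE_x$ for the corresponding expectation.

	Since $\Delta \log u = -|\nabla \log u|^2$, It\^o's formula gives
	\[
		\log u(Z_t) = \log u(z_0) + N_t + \tfrac{1}{2} \langle N \rangle_t, \qquad
		\langle N \rangle_t = \int_0^t |\nabla \log u(Z_s)|^2 \ud s,
	\]
	where $N$ is a continuous local martingale. The processes $\exp(\pm \frac{1}{2} N - \frac{1}{8} \langle N \rangle)$ are positive supermartingales, so $Y = \sup_t (|N_t| - \frac{1}{4} \langle N \rangle_t)$ has exponential tails. Hence $\EE_x Y < \infty$ for $\mu$-almost every $x$. Let $T$ be the first time at which $\Im Z = r$. Then
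	\begin{equation}
		\label{eq:ito}
		\tfrac{1}{4} \EE_x \langle N \rangle_T - C_x \leq \EE_x \log u(Z_T) \leq \tfrac{3}{4} \EE_x \langle N \rangle_T + C_x.
	\end{equation}
	Given $X = x$, the density of $\Re Z_T$ is $\calP_{2-r}(\xi) \calP_r(x - \xi)/k_x(z_0) \leq C_x \calP_r(x - \xi)$. By Harnack's inequality, the middle term in \eqref{eq:ito} equals $\log u(x + ir) + O_x(1)$. Next, let $g_r$ be the Green function of the Brownian motion in $\{\Im \zeta > r\}$ with pole at $z_0$. Then
	\[
		\EE_x \langle N \rangle_T = \int_r^\infty \int_\RR g_r(\xi + iy) \frac{\calP_y(x - \xi)}{k_x(z_0)} \frac{\delta(\xi + iy)^2}{y^2} \ud \xi \ud y.
	\]
	The range $y > 1$ contributes $O_x(1)$. For $r < y \leq 1$,
	\[
		\frac{g_r(\xi + iy)}{k_x(z_0)} \asymp (y - r) \frac{1 + x^2}{1 + \xi^2}.
	\]
	The last fraction is comparable to $1$ for $|\xi - x| \leq 1$. The range $|\xi - x| > 1$ contributes $O_x(1)$, both here and in $\calS(x, r)$. Replacing $y - r$ by $y$ costs $O(1)$, since $\delta \leq 1$. Thus $\EE_x \langle N \rangle_T$ is comparable to $\calS(x, r)$ up to $O_x(1)$.
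\end{proof}

\subsection{A kernel with heavier tails}
We also need an upper bound for a larger square function. Let
\[
	\calW_y(t) = \int_1^\infty \calP_{sy}(t) s^{-3/2} \ud s \asymp \frac{1}{y} \Big( 1 + \frac{|t|}{y} \Big)^{-3/2},
\]
and define
\[
	\delta_j(\xi) = \sup \big\{ \delta(z) : |\Re z - \xi| \leq y_j \leq \Im z \leq 2 y_j \big\}, \qquad
	\calG_j = \calW_{y_j} * \delta_j^2.
\]

\begin{lemma}
	\label{lem:eta}
	For all $x \in \RR$ and $J \in \NN_0$, we have $\sum_{j=0}^J \eta(x, y_j)^2 \lesssim 1 + \sum_{j=0}^J \calG_j(x)$.
\end{lemma}
\begin{proof}
	If $y_k \leq \Im \zeta \leq 2y_k$, then $\delta_k \geq \delta(\zeta)$ within distance $y_k$ of $\Re \zeta$. Hence
	\[
		\delta(\zeta)^2 \lesssim (|\zeta - x|/y_k)^{3/2} \calG_k(x).
	\]
	Let $r = y_j$ and $\Im z \geq 1$. Join $x + ir$ to $x + rz$ by the polygonal path through $x + ir|z|$ and $x + r\Re z + ir|z|$. Its hyperbolic length is at most $1 + 2\log|z|$, and its points satisfy $\Im \zeta \geq r$ and $|\zeta - x| \leq 2r|z|$. The number $|f(z)|$ is at most the hyperbolic length of the image of this path under $m$. Therefore
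	\[
		|f(z)| \lesssim (1 + \log|z|) |z|^{3/4} \sup_{k \leq j} 2^{-3(j-k)/4} \calG_k(x)^{1/2}.
	\]
	So $\eta(x, y_j)^2 \lesssim \sum_{k \leq j} 2^{-3(j-k)/2} \calG_k(x)$. We sum over $j$, using $\calG_k \lesssim 1$ for $k < 0$.
\end{proof}

\begin{proposition}
	\label{prop:weights}
	There is an absolute constant $C$ such that for $\mu$-almost every $x$ and all $J \in \NN_0$,
	\begin{equation}
		\label{eq:Gsum}
		\sum_{j=0}^J \calG_j(x) \leq C \log u_J^*(x) + C_x.
	\end{equation}
	Moreover, for every $\kappa > 0$ there is $L = L(\kappa)$ such that for $\mu$-almost every $x$ and all $J \in \NN_0$,
	\begin{equation}
		\label{eq:count}
		\#\big\{ 0 \leq j \leq J : y_j \text{ is not $L$-regular at } x \big\} \leq \kappa \log u_J^*(x) + C_x.
	\end{equation}
\end{proposition}
\begin{proof}
	Fix $K \geq 1$. The parameters $c \in (0, 1)$, $\theta \in (0, \frac{1}{20}]$ and $L$ are chosen below, and the implicit constants depend on none of $K, c, \theta, L$. Let $I_j$ be the set of points at which $y_j$ is not $L$-regular. Put
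	\[
		\psi_j = c \delta_j^2 + K \ind_{I_j}, \qquad
		H_j = \calW_{y_j} * \psi_j, \qquad
		w_j = \exp\Big( \theta \sum_{k=0}^j H_k \Big), \qquad
		v = u^{1-\theta}, \qquad v_j = u_j^{1-\theta},
	\]
	with $w_{-1} = 1$. We have $H_j \lesssim K$ and $|H_j'| \leq H_j/y_j$. Choosing $\theta$ so that $\theta K$ is small, we get
	\begin{equation}
		\label{eq:w}
		w_{j-1} \leq w_j \leq 2^{1/20} w_{j-1}, \qquad
		w_j(\xi') \lesssim \big(1 + |\xi - \xi'|/y_j\big)^{1/4} w_j(\xi).
	\end{equation}
	For $k \leq 0$, the integrals $\int u_k(\xi) (1 + |\xi|/y_k)^{1/2} \ud\xi$ are bounded, so H\"older's inequality gives
	\begin{equation}
		\label{eq:holder}
		\int_\RR v_k(\xi) \ud \xi = O_\mu\big(2^{|k|/20}\big), \qquad k \leq 0.
	\end{equation}
	By Harnack's inequality, every $v_k$ is integrable. Fix $J$, and consider the finite quantities
	\[
		\calI = \sum_{j=0}^J \int \delta_j^2 v_j w_j, \qquad
		\Xi = \sum_{0 \leq k \leq j \leq J} 2^{k-j} \int H_k v_j w_j,
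	\]
	where the integrals are taken over $\RR$ with respect to the Lebesgue measure. Below, $C_*$ denotes constants which are independent of $J$.

	\emph{Step 1: $\calI \lesssim \Xi + C_*$.} The function $v$ is positive and $-\Delta v = \theta(1 - \theta) v |m'|^2/u^2$. Apply the Riesz decomposition in $\{\Im z > y_{j+1}\}$, and keep the part of the Green potential coming from a disc of radius $y_j/4$ around a point where $\delta_j(\xi)$ is attained. Since $|m'|^2$ is subharmonic, Harnack's inequality yields
	\[
		v_j - \calP_{y_{j+1}} * v_{j+1} \gtrsim \theta \delta_j^2 v_j.
	\]
	Multiplying by $w_j$, integrating and summing by parts, we get
	\[
		\theta \calI \lesssim \int v_0 w_0 + \sum_{j=1}^J \int v_j \big( w_j - \calP_{y_j} * w_{j-1} \big).
	\]
	Since $\calP_{a+b} \geq \frac{a}{a+b} \calP_a$, we have $\calP_{y_j} * H_k \geq (1 - 2^{k-j}) H_k$ for $k < j$. Hence, by convexity of the exponential,
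	\[
		w_j - \calP_{y_j} * w_{j-1} \leq w_j \big( \log w_j - \calP_{y_j} * \log w_{j-1} \big) \leq \theta w_j \sum_{k=0}^j 2^{k-j} H_k,
	\]
	which completes this step.

	\emph{Step 2: $\Xi \lesssim (c + K \omega_L) \calI + C_*$, where $\omega_L \to 0$ as $L \to \infty$.} We have
	\[
		\calW_{y_k}(t) \big(1 + |t|/y_k\big)^{1/4} \lesssim \sum_{l \geq 0} 2^{-l/4} \calP_{y_{k-l}}(t).
	\]
	Moreover, $\calP_{y_{k-l}} * v_j \lesssim v_{k-l}$ for $j \geq k$, by superharmonicity and Harnack's inequality. Together with \eqref{eq:w}, this gives
	\begin{equation}
		\label{eq:Xi}
		\Xi \lesssim \sum_{k=0}^J \int \psi_k w_k \sum_{l \geq 0} 2^{-l/4} v_{k-l}.
	\end{equation}
	Let $T_{k,l} = (l+1) \sum_{j=k-l}^k \delta_j^2 v_j$ and $T_k = \sum_{l \geq 0} 2^{-l/8} T_{k,l}$. Since $|\sqrt{v_{j-1}} - \sqrt{v_j}| \lesssim \delta_j \sqrt{v_j}$, we have
	\begin{equation}
		\label{eq:T}
		\sqrt{v_{k-l}} - \sqrt{v_k} \lesssim \sqrt{T_{k,l}}.
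	\end{equation}
	Thus $\delta_k^2 v_{k-l} \lesssim T_{k,l}$, and so $\delta_k^2 \sum_l 2^{-l/4} v_{k-l} \lesssim T_k$.

	At a point of $I_k$ there is $l \geq 0$ with $v_{k-l} \gtrsim L^{1/2} 2^{l/4} v_k$. If $L$ is large, \eqref{eq:T} gives $v_{k-l} \lesssim T_{k,l}$ for this $l$. Hence $v_k \lesssim L^{-1/2} T_k$ on $I_k$. Now fix $l_1 \in \NN$. Using $v_{k-l} \leq 2^{l} v_k$ for $l \leq l_1$, and \eqref{eq:T} for $l > l_1$, we obtain
	\[
		\ind_{I_k} \sum_{l \geq 0} 2^{-l/4} v_{k-l} \lesssim \big( 2^{l_1} L^{-1/2} + 2^{-l_1/8} \big) T_k.
	\]
	Let $\omega_L$ be the infimum of the bracket over $l_1$. By \eqref{eq:Xi},
	\[
		\Xi \lesssim (c + K\omega_L) \sum_{k=0}^J \int T_k w_k
		\lesssim (c + K\omega_L) \sum_{k=0}^J \sum_{j \leq k} 2^{-(k-j)/10} \int \delta_j^2 v_j w_k.
	\]
	By \eqref{eq:w}, the terms of the double sum with $j \geq 0$ add up to $O(\calI)$. By \eqref{eq:w} and \eqref{eq:holder}, those with $j < 0$ add up to at most $C_*$.

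	\emph{Step 3: conclusion.} Choose $c$ to be a small absolute constant, and then $L = L(K)$ large. Steps 1 and 2 show that $\Xi$ is bounded independently of $J$. In particular, $\sum_{j \geq 0} \int H_j v_j w_j < \infty$. The functions $H_j$, $w_j$ and $u_j$ change by a bounded factor over distances of order $y_j$, and $\mu((\xi - y_j, \xi + y_j)) \leq 2 y_j u_j(\xi)$. Therefore, by Fubini's theorem,
	\[
		\sum_{j \geq 0} \int_\RR H_j w_j u_j^{-\theta} \ud \mu \lesssim \sum_{j \geq 0} \int H_j w_j v_j < \infty.
	\]
	As $w_j - w_{j-1} \leq \theta H_j w_j$, it follows that $w_J(x) \leq C_x u_J^*(x)^\theta$ for $\mu$-almost every $x$. In other words,
	\[
		\sum_{j=0}^J H_j(x) \leq \log u_J^*(x) + C_x.
	\]
	Since $H_j \geq c \calG_j$, we obtain \eqref{eq:Gsum}. If $y_j$ is not $9L$-regular at $x$, then $(x - y_j, x + y_j) \subset I_j$ by Harnack's inequality, and so $H_j(x) \gtrsim K$. Taking $K$ large gives \eqref{eq:count}.
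\end{proof}

\section{Proofs of the main theorems}
\label{sec:7}

\subsection{The two-sided estimate}
\label{sec:7a}
\begin{proof}[Proof of Theorem~\ref{thm:A}]
	Let $\ell_J = \log u_J^*(x)$. Splitting the Poisson integral into dyadic annuli gives $\calD_J \lesssim u_J^* \lesssim 1 + \calD_J$. Hence $\ell_J = \log \calD_J(x) + O_x(1)$ for $x \in \supp \mu$. By Proposition~\ref{prop:BM}, Lemma~\ref{lem:eta} and \eqref{eq:Gsum}, there is an absolute constant $C_1$ such that for $\mu$-almost every $x$,
	\begin{equation}
		\label{eq:two}
		\ell_J \leq C_1 \calS(x, y_J) + C_x, \qquad
		\sum_{j=0}^J \big( \calG_j(x) + \eta(x, y_j)^2 \big) \leq C_1 \ell_J + C_x.
	\end{equation}
	All the sums in this proof have bounded terms, so a fixed shift of the index changes them by $O(1)$. Thus the last two inequalities of Theorem~\ref{thm:A} follow from \eqref{eq:two} and Corollary~\ref{cor:upper}.

	To prove the first inequality, take $L$ from \eqref{eq:count} with $\kappa = 1/(4C_1)$. Let $S = 2^l$ and $\Lambda = 2^\lambda \geq S$ be powers of two as in Theorem~\ref{thm:flat}. Set
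	\[
		\Delta_j = \sup \big\{ \delta(z) : |\Re z - x| \leq \Lambda y_j, \ y_j \leq \Im z \leq 2y_j \big\}.
	\]
	For $y_j \leq y \leq 2y_j$ and $|t| > \Lambda y_j$, we have $\calP_y(t) \lesssim \Lambda^{-1/2} \calW_{y_j}(t)$. Hence, with an absolute constant $C_2$,
	\[
		\calS(x, y_J) \leq \sum_{j=1}^J \big( \Delta_j^2 + C_2 \Lambda^{-1/2} \calG_j(x) \big).
	\]
	If $r = y_{j+\lambda}$ is $L$-regular at $x$, then Theorem~\ref{thm:flat} gives
	\[
		\Delta_j \leq \Lambda^{-1} \eta(x, y_{j+\lambda}) + C \Gamma_{j+\lambda-l}(x).
	\]
	We may take $C \geq 1$, so this also holds when $\calN_{j+\lambda-l}(x)$ is empty. For the remaining $j$ we use $\Delta_j \leq 1$ and \eqref{eq:count}. In view of \eqref{eq:two}, we arrive at
	\[
		\ell_J \leq 2 C_1 C^2 \sum_{j=0}^J \Gamma_j(x)^2 + \Big( \tfrac{1}{4} + 2 C_1^2 \Lambda^{-2} + C_1^2 C_2 \Lambda^{-1/2} \Big) \ell_J + C_x.
	\]
	For $\Lambda$ large the bracket is at most $\frac{1}{2}$, and the corresponding term is absorbed by the left-hand side.
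\end{proof}

\subsection{Spectral type and dimension}
\label{sec:7b}
\begin{proof}[Proof of Theorem~\ref{thm:B}]
	By the differentiation theorem for measures, $\sup_J \calD_J(x)$ is finite almost everywhere for the absolutely continuous part of $\mu$, and infinite almost everywhere for its singular part. It remains to apply Theorem~\ref{thm:A}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
	By Proposition~\ref{prop:BM} and the monotonicity of $\calS$, the numbers $\log u_J(x)$ and $\log u_J^*(x)$ are comparable up to $O_x(1)$. So Theorem~\ref{thm:A} holds with $u_J$ in place of $\calD_J$. Let $\Theta_J(x) = \mu((x - y_J, x + y_J))/y_J$. Then $\Theta_J \leq 2u_J$. Summing over the dyadic intervals $I$ of length $y_J$, we get
	\[
		\int_\RR \frac{u_J}{\Theta_J} \ud\mu \leq \sum_I y_J \sup_I u_J \lesssim \int_\RR u_J(\xi) \ud\xi = \pi.
	\]
	By the Borel--Cantelli lemma, for $\mu$-almost every $x$ we have $u_J(x) \leq J^2 \Theta_J(x)$ for large $J$. Hence $\log u_J(x) = \log \Theta_J(x) + o(J)$. The upper and the lower limit of $J^{-1} \log_2 \Theta_J(x)$ are $1 - d_-(x)$ and $1 - d_+(x)$, which proves the first part.

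	Condition (a) holds if and only if $d_- = 1$ $\mu$-almost everywhere, see \cite[Chapter 10]{Falconer}. A bounded non-negative sequence has Ces\`aro limit zero if and only if it tends to zero along a set of density one. This proves the equivalences.
\end{proof}

The next corollary does not refer to the grouping of degrees.

\begin{corollary}
	\label{cor:clock}
	Let $X$ be a Borel set on which $s_n(x) \to 0$.
	\begin{enumerate}[\rm (i)]
		\item If $\limsup_{n} \gamma_n(x) \leq \gamma < 1$ on $X$, then $\mu$ vanishes on all Borel subsets of $X$ of Hausdorff dimension less than $1 - C\gamma^2$, where $C$ is an absolute constant.
		\item If $\gamma_n(x) = O_x(|\log s_n(x)|^{-\kappa})$ on $X$ for some $\kappa > \frac{1}{2}$, then $\mu$ is absolutely continuous on $X$.
	\end{enumerate}
\end{corollary}
\begin{proof}
	If $\gamma_n(x) < 1$, then $s_{n-1}(x) \leq 3 s_n(x)$ by Lemma~\ref{lem:nodes}. Hence in both cases $\calN_j(x)$ is non-empty for large $j$. We get $\limsup_j \Gamma_j(x) \leq \gamma$ in (i), and $\Gamma_j(x) = O_x(j^{-\kappa})$ in (ii). Now we apply Theorems \ref{thm:C} and \ref{thm:B}.
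\end{proof}

\section{Examples}
\label{sec:8}

\subsection{Periodic modulations}
\begin{example}
	Under the hypotheses of \cite[Theorem D]{ST}, the measure $\mu$ is absolutely continuous with positive density on a half-line $\Lambda_-$. Bulk universality holds there at an explicit scale $1/\rho_n$, and no rate is given. Since $\rho_n s_n(x)$ has a finite positive limit, Theorem~\ref{thm:B} yields
	\[
		\sum_{j=0}^\infty \sup \big\{ \varepsilon_n(x)^2 : 2^j \leq \rho_n < 2^{j+1} \big\} < \infty
	\]
	for Lebesgue almost every $x \in \Lambda_-$, where empty suprema are omitted. If the bounded variation hypothesis of \cite{ST} is dropped, Theorems \ref{thm:A}--\ref{thm:C} still apply as long as $\mu$ is determinate.
\end{example}

\subsection{Singular measures}
\begin{example}
	The sparse Jacobi parameters of \cite{Breuer} give measures which are singular on $(-2, 2)$ and have bulk universality at scale $1/n$ at every point of this interval. Thus $\Gamma_j(x) \to 0$ there. By Theorem~\ref{thm:B}, nevertheless $\sum_j \Gamma_j(x)^2 = \infty$ for $\mu$-almost every $x \in (-2, 2)$.
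\end{example}

\begin{example}
	Let $\mu$ be the law of $\sum_{j \geq 1} \omega_j 2^{-j}$, where $\omega_j \in \{0, 1\}$ are independent and equal to $1$ with probability $\frac{1}{2} + \kappa$, for some $0 < \kappa < \frac{1}{2}$. At $\mu$-almost every point the local dimension is the binary entropy of $\frac{1}{2} + \kappa$, so $1 - d_\pm \asymp \kappa^2$. By Theorem~\ref{thm:C}, for $\mu$-almost every $x$ and all large $J$,
	\[
		\frac{1}{J} \sum_{j=0}^J \Gamma_j(x)^2 \asymp \frac{1}{J} \sum_{j=0}^J \calE_j(x)^2 \asymp \kappa^2.
	\]
\end{example}

\begin{example}
	\label{ex:cantor}
	Let $\mu$ be the law of $\sum_{j \geq 1} \omega_j 2^{-j}$, where $\omega_j = 0$ if $j$ is a perfect square, and the other $\omega_j$ are independent fair bits. The support of $\mu$ is a Cantor set of Lebesgue measure zero. Dyadic intervals of length $2^{-J}$ have mass at most $2^{-J + \sqrt{J}}$, so $\mu$ has dimension one. By Theorem~\ref{thm:C}, at $\mu$-almost every point bulk universality holds along a set of scales of density one.

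	It does not hold along all scales at any point $x \in \supp \mu$. Indeed, let $\varrho \geq 32$, let $j$ be a perfect square, and let $n \in \calN_{j+2}(x)$. The support has a gap of length $2^{-j} \geq 4 s_n(x)$ which lies within distance $2^{-j+1} \leq 32 s_n(x)$ of $x$. If $\varepsilon_n(x)$ were small, this gap would contain two zeros of $K_n(x, \cdot)$, contrary to Lemma~\ref{lem:nodes}. Hence $\calE_{j+2}(x) \gtrsim 1$.
\end{example}

\end{document}
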